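\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\title[The threshold for counting linear spaces]{The threshold for counting linear spaces\\ on complete intersections over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\K{\mathbb K}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\T{\mathbb T}
\def\V{\mathbb V}\def\Z{\mathbb Z}\def\FF{\mathbb F}\def\EE{\mathbb E}
\def\OK{\mathcal O}\def\cE{\mathcal E}\def\cA{\mathcal A}\def\cY{\mathcal Y}
\def\x{\mathbf x}\def\y{\mathbf y}\def\z{\mathbf z}\def\n{\mathbf n}
\def\bt{\mathbf t}\def\bj{\mathbf j}\def\bk{\mathbf k}\def\bQ{\mathbf Q}
\def\fa{\mathfrak a}\def\fd{\mathfrak d}\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fM{\mathfrak M}
\def\D{\,\mathrm d}\def\eps{\varepsilon}
\renewcommand\le{\leqslant}\renewcommand\ge{\geqslant}
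\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sing}{Sing}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We count $m$-tuples of integral vectors whose span lies on the zero locus of $R$ forms of degree $d$ over a number field. The expected asymptotic formula holds once the singular locus has codimension at least $(1+o(1))dR\binom{m+d-2}{d-1}$ as $m\to\infty$, independently of the field. Both the order of growth and the leading constant in this condition are best possible.
\end{abstract}

\maketitle

\section{Introduction}

The circle method counts integral points on a variety when there are enough variables, but it is rarely known how many are enough. For zeros of forms the standard condition is due to Birch \cite{Bir}, and was carried to number fields by Skinner \cite{Sk}. Rydin Myerson \cite{RM1,RM2} has made it linear in the number of forms in degrees two and three, and Diao and Wurzinger \cite{DW} have saved a factor of order $d$ for one form of degree $d$ over $\Q$. These conditions remain far from what is expected. Brandes \cite{B14,B17} extended the theorems of Birch and Skinner from points to linear spaces. We show that, for linear spaces of large dimension, the number of variables needed can be determined asymptotically.

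Let $\K$ be a number field of degree $n$, whose ring of integers $\OK$ has basis $\omega_1,\dots,\omega_n$. Let $\mathcal B\subset\K\otimes\R$ consist of the elements whose coordinates in this basis lie in $[-1,1]$. Given forms $F^{(1)},\dots,F^{(R)}\in\K[x_1,\dots,x_s]$ of degree $d\ge2$, denote by $N_m(P)$ the number of $\x_1,\dots,\x_m\in(\OK\cap P\mathcal B)^s$ such that
\begin{equation}\label{sys}
F^{(\rho)}(t_1\x_1+\dots+t_m\x_m)=0\qquad(1\le\rho\le R)
\end{equation}
identically in $t_1,\dots,t_m$. This is a system of $Rr$ equations, where $r=\binom{m+d-1}{d}$. Let $\sing^*\mathbf F\subset\mathbb A^s$ be the locus where the Jacobian matrix of the forms has rank less than $R$. The main theorem of \cite{B17} gives an asymptotic formula for $N_m(P)$ when
\begin{equation}\label{old}
s-\dim\sing^*\mathbf F>2^{d-1}(d-1)Rr(R+1).
\end{equation}

\begin{thm}\label{main}
For each $d\ge2$ there is a number $\nu=\nu(d)>0$ with the following property. Suppose that $m$ is sufficiently large in terms of $d$ and $R$ alone, and that
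\begin{equation}\label{new}
s-\dim\sing^*\mathbf F\ge(1+m^{-\nu})\,dR\binom{m+d-2}{d-1}.
\end{equation}
Then
\begin{equation}\label{asymp}
N_m(P)=cP^{n(ms-Rrd)}+O\big(P^{n(ms-Rrd)-1/3}\big).
\end{equation}
The constant $c$ is the absolutely convergent product of the local densities. It is positive if the system \eqref{sys} has a non-singular solution over every completion of $\K$.
\end{thm}

The right-hand side of \eqref{old} exceeds that of \eqref{new} by a factor asymptotic to $2^{d-1}(d-1)(R+1)m/d^2$. No further constant factor can be saved, because of the solutions with $\x_m=\mathbf 0$. To see this, let $m\ge2$, let $s\ge2R$ be even, and take
\[
F^{(\rho)}(\y,\z)=\sum_{i=1}^{s/2}i^{\rho-1}(y_i^d-z_i^d).
\]
By Vandermonde's determinant, $\dim\sing^*\mathbf F=2R-2$. Put $r_0=\binom{m+d-2}{d}$. A solution with $\x_m=\mathbf 0$ is a pair of $(m-1)$-tuples at which $Rr_0$ forms of degree $d$ take the same values. By Cauchy's inequality there are $\gg P^{n((m-1)s-Rr_0d)}$ such pairs. Since $r-r_0=\binom{m+d-2}{d-1}$, this contradicts \eqref{asymp} when $s<dR\binom{m+d-2}{d-1}$. Together with Theorem~\ref{main}, this gives the following.

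\begin{thm}\label{sharp}
Let $s_\K(d,R,m)$ be the least integer such that \eqref{asymp} holds, for some constant $c$, whenever $s-\dim\sing^*\mathbf F\ge s_\K(d,R,m)$. For $m$ large in terms of $d$ and $R$, and for every number field $\K$,
\[
dR\binom{m+d-2}{d-1}-2R<s_\K(d,R,m)<(1+m^{-\nu})\,dR\binom{m+d-2}{d-1}+1.
\]
In particular, $s_\K(d,R,m)\sim dRm^{d-1}/(d-1)!$ as $m\to\infty$.
\end{thm}

We do not determine the exact threshold, and our exponent $\nu$ is small. For small $m$ we obtain nothing beyond \eqref{old}.

The same leading constant occurs, for $R=1$, in the critical exponent of the Parsell--Vinogradov systems. These govern linear spaces on diagonal hypersurfaces, and were treated by Parsell, Prendiville and Wooley \cite{PPW} and, sharply, by Guo and Zhang \cite{GZ}. That work depends on the diagonal structure. On the geometric side, Beheshti and Riedl \cite{BR} showed that the variety of $(m-1)$-planes on a smooth complex hypersurface is irreducible of the expected dimension when $s\ge2\binom{m+d-2}{d-1}+m$. Mishra \cite{Mi} has used the circle method over function fields to obtain this conclusion in characteristic greater than $d$, with a number of variables of order $m^d$.
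\medskip

Our proof rests on the fact that, for large $m$, nearly all of the $Rr$ equations involve $d$ distinct vectors and are linear in each of them. In \S\ref{s:ml} we bound the number of solutions of these equations with a small loss in the exponent, using an induction on scales and an entropy inequality over a finite field. This step dictates the constant in \eqref{new}. In \S\ref{s:exp} we deduce that a minor arc phase still oscillates on the lattice cut out by the linear equations, with very few exceptions. The resulting saving outweighs the $O(m^{d-2})$ non-linear equations in which any one vector occurs. In \S\ref{s:circ} we use the action of $\mathrm{GL}_m(\Z)$ to turn this into a treatment of all the minor arcs, and \S\ref{s:local} completes the proof.

Several ideas come from elsewhere. Isolating the coefficient of one equation at a time is due to Brandes \cite{B14}. Exploiting linearity in one vector at a time to compare counts in boxes with counts modulo a prime occurs in work of Lampert and Ziegler \cite{LZ} and of Baily and Lampert \cite{BL}. Lemmas~\ref{drop} and~\ref{bias} adapt Lovett's arguments on analytic rank \cite{Lo}, and Lemma~\ref{glue} is in the spirit of the restriction theorems of Bri\"et and Castro-Silva \cite{BC}. Bounding the singular series and integral by means of a minor arc estimate at another scale is a known device, used for example in \cite[\S4]{B17}.

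\section{Notation and Setting}

Write $\V=\K\otimes\R=\prod_{v\mid\infty}\K_v$ and $n_v=[\K_v:\R]$. For $\x\in\V^N$, let $|\x|$ be the largest modulus of a coordinate with respect to $\omega_1,\dots,\omega_n$, and let $|\x_v|$ be the Euclidean norm of the component at $v$. Put $e(x)=e^{2\pi i\Tr x}$. If $\fd$ is the different, then $\T=\V/\fd^{-1}$ is the dual group of $\OK$. Frequencies are integrated so that $\T$ has volume $1$, and other variables so that $\V/\OK$ has volume $1$. We abbreviate
\[
\Pi=P^n,\qquad s^*=s-\dim\sing^*\mathbf F,\qquad E=ms-Rrd,\qquad[m]=\{1,\dots,m\}.
\]
The real number $P$ is large, and $\eps>0$ is arbitrary. Implied constants, and constants called $C$, may depend on $\K$, $\mathbf F$, $m$ and $\eps$. They never depend on $P$, or on the subgroups, frequencies and right-hand sides that occur. Constants in $O_d$ and $O_{d,R}$ depend only on the subscripts.

Let $\Phi=(\Phi^{(1)},\dots,\Phi^{(R)})$ be the symmetric $d$-linear map with $\Phi(\x,\dots,\x)=\mathbf F(\x)$. After scaling, its coefficients lie in $\OK$. For a tuple $X=(\x_1,\x_2,\dots)$ and a multiset $\bj=\{j_1,\dots,j_d\}$, put $\Phi_\bj(X)=\Phi(\x_{j_1},\dots,\x_{j_d})$. Then \eqref{sys} says that $\bm\Phi(X)=\mathbf 0$, where $\bm\Phi=(\Phi_\bj)$ and $\bj$ runs over the $r$ multisets from $[m]$. A set of $d$ distinct indices is called an \emph{edge}. We write $X_S=(\x_j)_{j\in S}$.

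Let $\mathcal Z\subset\mathbb A^{(d-1)s}$ be the locus where the $R\times s$ matrix of $\Phi(\z_1,\dots,\z_{d-1},\cdot)$ has rank less than $R$. It is a cone which meets the diagonal in $\sing^*\mathbf F$, so its codimension is at least $s^*$. Hence it has $O(Y^{n((d-1)s-s^*)})$ integral points of size at most $Y$, for $Y\ge1$. Its reduction modulo a prime of large norm $q$ has $O(q^{(d-1)s-s^*})$ points.

For a subgroup $\Lambda\subset\OK^N$, let $\Lambda[Y]=\{\z\in\Lambda:|\z|\le Y\}$. Covering by cubes and taking differences, we have
\begin{equation}\label{coset}
\#\{\z\in\z_0+\Lambda:|\z|\le CY\}\ll|\Lambda[Y]|\qquad(Y>0).
\end{equation}
Consequently, if a homomorphism takes at most $W$ values on $\Lambda[P]$, then its kernel $\Lambda'\subset\Lambda$ satisfies
\begin{equation}\label{pigeon}
|\Lambda'[P]|\gg|\Lambda[P]|/W.
\end{equation}
If $y\in\V^\times$ and $\fa$ is a fractional ideal, then the lattice $y\fa$ has a non-zero point $x$ with $|x|\ll(|\Nm y|\Nm\fa)^{1/n}$, by Minkowski's theorem. It also contains the independent points $\omega_lx$, so its covering radius obeys the same bound.

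For $\gamma\in\K^N$, let $\fq(\gamma)$ be the ideal of all $a\in\OK$ with $a\gamma\in(\fd^{-1})^N$. For $\beta\in\V^N$, define the \emph{height}
\[
h(\gamma,\beta)=\Nm\fq(\gamma)\prod_{v\mid\infty}\max\{1,P^d|\beta_v|\}^{n_v}.
\]
The major arcs $\fM(H)\subset\T^N$ consist of the points $\gamma+\beta$ with $h(\gamma,\beta)\le H$. A point of $\T^N$ has at most one representation of height at most $\Pi^{1/2}$. Indeed, given two, with ideals $\fq$ and $\fq'$, a non-zero coordinate of $\beta-\beta'$ would lie in $(\fq\fq'\fd)^{-1}$ and have norm $\ll\Pi^{1-d}/\Nm(\fq\fq')$, which is impossible.

Call a finitely supported probability measure on an abelian group \emph{positive definite} if its Fourier transform is non-negative.

\begin{lem}\label{drop}
Let $\z_1,\dots,\z_k,\y$ be independent random variables, the $\z_i$ having positive definite laws. Let $\varphi=\sum_{A\subset[k]}\varphi_A$, where $\varphi_A$ is an $\R/\Z$-valued function of $\y$ and $(\z_i)_{i\in A}$ which is additive in each of these $\z_i$. Then $|\EE e^{2\pi i\varphi}|\le\EE e^{2\pi i\varphi_{[k]}}$.
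\end{lem}

\begin{proof}
Average first over $\z_1$. The terms with $1\in A$ give a non-negative factor. The others give a factor of modulus one, which may be discarded. Repeat with $\z_2,\dots,\z_k$.
\end{proof}

\section{Multilinear Equations}\label{s:ml}

In this section $M$ is an integer, large in terms of $d$ and $R$. We put
\[
L=\binom{M-1}{d-1},\qquad L'=\binom{M}{d-2},\qquad\cE=M^{d-1/5},
\]
and assume that
\begin{equation}\label{Mcond}
s^*\ge dRL+3RL'+4.
\end{equation}

\begin{prop}\label{upper}
Let $i\le M$, and let $\mathcal H$ be a family of edges contained in $[i]$. Uniformly in $\n_I\in\OK^R$, we have
\[
\#\{X\in\OK^{is}[CP]:\Phi_I(X)=\n_I\ \ (I\in\mathcal H)\}\ll\Pi^{is-dR|\mathcal H|+\cE}.
\]
\end{prop}

We first work over the residue field $\FF$ of a prime $\fp$ of large norm $q$. Let $X$ be a random $M$-tuple of vectors in $\FF^s$ such that $\Phi_I(X)=\mathbf 0$ for every edge $I\subset[M]$. We use $\mu$ for its law, and for the marginal and conditional laws. For $j\in[M]$ and $S\subset[M]$, define the random variable
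\[
\delta_j(S)=s+\log_q\mu(\x_j\mid X_{S\setminus\{j\}}).
\]
If the $RL$ linear equations satisfied by $\x_j$ were always independent, we would expect $\delta_j([M])\ge RL$. They need not be independent, but the inequality almost survives on average over $j$.

\begin{lem}\label{entropy}
With probability $1-o(1)$ as $q\to\infty$, uniformly in $\mu$, we have
\[
\sum_{j=1}^M\delta_j([M])\ge dR\binom Md-\tfrac12\cE.
\]
\end{lem}

\begin{proof}
Put $\tau=1/(10dM)$. If $\mu'$ is a measure of total mass $O(1)$ on the space of tuples $X_S$, then
\begin{equation}\label{markov}
\mu(X_S)\ge q^{-\tau}\mu'(X_S)
\end{equation}
with probability $1-O(q^{-\tau})$. We shall use $O(1)$ such inequalities, and we assume that they all hold. Taking the measures $q^{-s}\mu(X_S)$ and $\mu(X_{S'})\mu(\x_j\mid X_S)$, with $j\notin S'$, we obtain
\begin{equation}\label{mono}
\delta_j(S)\ge-\tau,\qquad\delta_j(S')\ge\delta_j(S)-\tau\quad(S\subset S').
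\end{equation}

Let $S\subset[M]$, and let $G$ range over its subsets of size $d-2$. To a family $\gamma=(\gamma_G)$ of vectors in $\FF^R$ we attach the bilinear form
\[
B_\gamma(\y,\z)=\sum_G\gamma_G\cdot\Phi(X_G,\y,\z).
\]
For an integer $t\ge0$, call $G$ \emph{$t$-degenerate} if some $\gamma$ has $\gamma_G\ne\mathbf 0$ and $\rk B_\gamma\le t$. This property depends only on $X_S$. Let $\psi$ be a non-trivial additive character of $\FF$, so that $q^{-\rk B_\gamma}=\EE_{\y,\z}\psi(B_\gamma(\y,\z))$. Fix $X_{S\setminus G}$ and $\gamma$ with $\gamma_G\ne\mathbf 0$, and let $X_G$ be uniformly distributed. Lemma~\ref{drop} and the bound for $\mathcal Z$ give
\[
\EE_{X_G}q^{-\rk B_\gamma}\le\EE_{X_G,\y,\z}\psi(\gamma_G\cdot\Phi(X_G,\y,\z))\ll q^{-s^*}.
\]
There are at most $q^{RL'}$ choices of $\gamma$, so the proportion of $X_G$ for which $G$ is $t$-degenerate is $O(q^{RL'+t-s^*})$. Apply \eqref{markov} to the restriction to this event of the measure $q^{s^*-t-RL'-s|G|}\mu(X_{S\setminus G})$. By the chain rule and \eqref{mono}, we find that
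\begin{equation}\label{degen}
\sum_{l\in G}\delta_l(S)\ge s^*-t-RL'-d\tau\qquad\text{if $G$ is $t$-degenerate.}
\end{equation}

Next let $i,j\notin S$ be distinct, and let $a,b\in[0,s]$ be integers. Fix $X_S$, and let $\mathcal G$ be the set of $G$ which are not $(a+b+2RL')$-degenerate. Let $f_i$ be the function $\mu(\x_i\mid X_S)$, replaced by zero where it exceeds $q^{a-s}$. Define $f_j$ in the same way using $b$. Then $\|f_i\|_2^2\le q^{a-s}$ and $\|f_j\|_2^2\le q^{b-s}$. The matrix $(\psi(B_\gamma(\y,\z)))$ has operator norm $q^{s-\frac12\rk B_\gamma}$. Hence each non-zero $\gamma$ supported on $\mathcal G$ satisfies
\[
\Big|\sum_{\y,\z}f_i(\y)f_j(\z)\psi(B_\gamma(\y,\z))\Big|\le q^{(a+b-\rk B_\gamma)/2}\le q^{-RL'}.
\]
Summing over all $\gamma$ supported on $\mathcal G$ shows that the measure
\[
q^{R|\mathcal G|}\mu(X_S)f_i(\x_i)f_j(\x_j),
\]
restricted to the solutions of $\Phi(X_G,\x_i,\x_j)=\mathbf 0$ for $G\in\mathcal G$, has mass at most $2$. We apply \eqref{markov} to it for all $a,b$, and then take $a=\lceil\delta_i(S)\rceil$ and $b=\lceil\delta_j(S)\rceil$. This gives
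\[
\delta_j(S\cup\{i\})\ge\delta_j(S)+R|\mathcal G|-\tau.
\]
By \eqref{Mcond} and \eqref{degen}, the set $\mathcal G$ contains every $G$ for which the edge $I=G\cup\{i,j\}$ has $\sum_{l\in I}\delta_l(S)\le dRL+1$.

Now let $S\subset S'$, and let $\cA$ be a family of edges with $\sum_{l\in I}\delta_l(S')\le dRL$ for all $I\in\cA$. Adding the elements of $S'\setminus(S\cup\{j\})$ one at a time, and using \eqref{mono}, we conclude that
\begin{equation}\label{incr}
\delta_j(S')\ge\delta_j(S)-1+R\,\#\{I\in\cA:j\in I,\ I\setminus\{j\}\subset S',\ I\setminus\{j\}\not\subset S\}.
\end{equation}

The rest of the proof is combinatorial, and $X$ is now fixed. Put $\ell=\lfloor M^{1/4}\rfloor$ and $Y=RM^{d-3/2}\log M$. Write $\deg_j\cA$ for the number of edges in $\cA$ containing $j$. Starting from $u_j(\ell)=\delta_j([M])$, define for $k=\ell,\dots,1$
\[
\cA_k=\Big\{I:\sum_{j\in I}u_j(k)\le dRL\Big\},\qquad u_j(k-1)=u_j(k)-\frac R\ell\deg_j\cA_k+Y.
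\]
Give the indices in $[M]$ independent random times in $[\ell]$, the time being at most $k$ with probability $(k/\ell)^{1/(d-1)}$. Let $S_k$ be the set of indices with time at most $k$. For $(S,S',\cA)=(S_{k-1},S_k,\cA_k)$, the cardinality in \eqref{incr} has mean $\ell^{-1}\deg_j\cA_k$. It changes by at most $M^{d-2}$ when one time is altered. By McDiarmid's inequality \cite{Mc}, it falls below its mean by more than $Y/(2R)$ with probability at most $\exp(-\frac12\log^2M)$. We may therefore choose the times so that this happens for no pair $(j,k)$. Downward induction on $k$, using \eqref{incr}, then gives $\delta_j(S_k)\le u_j(k)$ for all $j$ and $k$.

In particular, the numbers $a_j=u_j(0)+\tau$ are non-negative. Since $\deg_j\cA_k\le L$, we have $u_j(k)\le a_j+kRL/\ell$. Hence each edge $I$ belongs to $\cA_k$ for at least
\[
\ell\Big(1-\frac1{dRL}\sum_{j\in I}a_j\Big)-1
\]
values of $k\in[\ell]$. Each index lies in exactly $L$ edges, so
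\begin{align*}
\sum_j\delta_j([M])&=\sum_ju_j(0)+\frac{dR}\ell\sum_{k=1}^\ell|\cA_k|-M\ell Y\\
&\ge\sum_ja_j-M\tau+dR\binom Md\Big(1-\frac1\ell\Big)-\sum_ja_j-M\ell Y.
\end{align*}
The $a_j$ cancel, and what remains is $dR\binom Md-O_{d,R}(M^{d-1/4}\log M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
We may assume that $i=M$ and that $\mathcal H$ contains all edges. Otherwise, adjoin $M-i$ free vectors and sum over the $O(\Pi^{dR})$ possible values at each missing edge. Given the other vectors, $\x_j$ lies in a coset of the group of solutions of the homogeneous equations in which it occurs. Applying \eqref{coset} for each $j$ in turn, we may assume that all $\n_I$ vanish and that $C=1$.

For $\bk\in\Z^M$, let $N(\bk)\ge1$ be the number of solutions with $|\x_j|\le q^{k_j/n}$ for all $j$, and put $f(\bk)=\log_qN(\bk)$. Let $\mu$ be the law of the reduction modulo $\fp$ of a uniformly chosen solution. Choose a non-zero $y\in\fp^{-1}$ with $|y|\ll q^{-1/n}$. Fix all vectors except $\x_j$, and let $\Lambda$ be the group of admissible $\x_j\in\OK^s$. If $\x_j,\x_j'\in\Lambda$ are congruent modulo $\fp$, then $y(\x_j-\x_j')\in\Lambda$. Each residue class thus contains $O(|\Lambda[q^{(k_j-1)/n}]|)$ points of $\Lambda[q^{k_j/n}]$, with a constant independent of $\fp$.

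For any $\lambda>0$, at most $1/\lambda$ residue classes have conditional probability at least $\lambda$. Summing over the other vectors, we see that $O(N(\bk-\mathbf e_j)/\lambda)$ solutions have $\delta_j([M])\ge s+\log_q\lambda$, where $\mathbf e_j$ is the $j$-th unit vector. Take $\lambda=q^{1/M}N(\bk-\mathbf e_j)/N(\bk)$. Then, with probability $1-O(q^{-1/M})$,
\[
\delta_j([M])\le s+1/M+f(\bk-\mathbf e_j)-f(\bk)\qquad(1\le j\le M).
\]
Now fix $\fp$ so large that, for every $\bk$, these inequalities and that of Lemma~\ref{entropy} hold simultaneously for some solution. It follows that
\[
f(\bk)\le\frac1M\sum_{j=1}^Mf(\bk-\mathbf e_j)+\frac\Gamma M,\qquad\Gamma=Ms-dR\binom Md+\tfrac12\cE+1.
\]
Iterate this $Mk$ times from $(k,\dots,k)$. The coordinates of the endpoint of the associated random walk have mean zero and variance at most $k$. Trivially $f(\bk)\le s\sum_j|k_j|+O(1)$, so we obtain $f(k,\dots,k)\le k\Gamma+O(\sqrt k)$. The proposition follows on taking $k=\lceil\log_q\Pi\rceil$.
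\end{proof}

\section{Exponential Sums}\label{s:exp}

Fix $\xi\in\T^R$. For positive definite measures $\mu_1,\dots,\mu_d$ on $\OK^s$, define the \emph{bias}
\[
b(\mu_1,\dots,\mu_d)=\EE\,e\big(d!\,\xi\cdot\Phi(\z_1,\dots,\z_d)\big),
\]
where the $\z_i$ are independent with laws $\mu_i$. It is symmetric in its arguments and lies in $[0,1]$. For a subgroup $\Lambda\subset\OK^s$, let $\mu_{\Lambda,C}$ be the law of the difference of two independent uniform elements of $\Lambda[CP]$. This measure is positive definite. By \eqref{coset}, its values are $\ll|\Lambda[P]|^{-1}$ everywhere, and $\gg|\Lambda[P]|^{-1}$ on $\Lambda[CP/2]$. We write $\mu_\Lambda=\mu_{\Lambda,1}$ and $b(\Lambda)=b(\mu_\Lambda,\dots,\mu_\Lambda)$.

\begin{lem}\label{bias}
Let $\bm\mu=(\mu_{\Lambda_2},\dots,\mu_{\Lambda_d})$, and let $\mu,\mu'$ be positive definite.
\begin{enumerate}
\item[(i)] If $\mu$ is supported on $\Lambda[CP]$, then
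\[
b(\mu_\Lambda,\bm\mu)\ll b(\mu,\bm\mu)\ll|\Lambda[P]|\,\|\mu\|_\infty\,b(\mu_\Lambda,\bm\mu).
\]
\item[(ii)] We have $b(\mu,\bm\mu)\,b(\mu',\bm\mu)\ll b(\mu*\mu',\bm\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
The quantity $b(\mu,\bm\mu)$ is the integral against $\mu$ of a non-negative function, so it respects pointwise inequalities between measures. It is also an average of values of the Fourier transform of $\mu$, so it does not increase when $\mu$ is convolved with a positive definite measure. For any fixed $C'$ and sufficiently large $C''$, we have $\mu_{\Lambda,C'}\ll\mu_{\Lambda,C''}*\mu$ pointwise. Hence $b(\mu_{\Lambda,C'},\bm\mu)\ll b(\mu,\bm\mu)$, which contains the lower bound in (i). For the upper bound, note that $\mu\ll|\Lambda[P]|\,\|\mu\|_\infty\,\mu_{\Lambda,2C}$, and apply the inequality just proved with $\mu_\Lambda$ in place of $\mu$.

For (ii), let $Z=(\z_2,\dots,\z_d)$ and $Z'$ be independent with law $\prod_i\mu_{\Lambda_i}$. The left-hand side is $\EE f(Z)f'(Z')$, where $f,f'\ge0$ are values of the Fourier transforms of $\mu,\mu'$. The joint law of $Z$ and $H=Z'-Z$ is $\ll\prod_i\mu_{\Lambda_i}\times\prod_i\mu_{\Lambda_i,8}$. The left-hand side is therefore
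\[
\ll\sup_H\EE\,e\big(d!\,\xi\cdot(\Phi(\z,Z)+\Phi(\z',Z+H))\big),
\]
where $\z,\z'$ have laws $\mu,\mu'$. By Lemma~\ref{drop} the supremum is attained at $H=0$, where the value is $b(\mu*\mu',\bm\mu)$.
\end{proof}

The next lemma shows that a small bias cannot become large on each of $d+1$ subgroups, unless their intersection is unexpectedly large.

\begin{lem}\label{glue}
Let $\Lambda_0,\dots,\Lambda_d\subset\Lambda$ be the kernels of homomorphisms on $\Lambda$, each taking $O(W)$ values on $\Lambda[P]$. Put $\Lambda_\cap=\bigcap_l\Lambda_l$ and $Z=|\Lambda_\cap[P]|\,W^{d+1}/|\Lambda[P]|$. Then, with $C_d=(d+1)^d$,
\[
b(\Lambda)\gg\big(Z^{-1}\min_lb(\Lambda_l)\big)^{C_d}.
\]
\end{lem}

\begin{proof}
Put $\Lambda^l=\bigcap_{i\ne l}\Lambda_i$. By \eqref{pigeon}, we have $Z\gg1$ and $|\Lambda^l[P]|\gg|\Lambda[P]|W^{-d}$. If $\z=\z_0+\dots+\z_d$ with $\z_l\in\Lambda^l$, then $\z$ determines each $\z_l$ modulo $\Lambda_\cap$. Hence $\mu=\mu_{\Lambda^0}*\dots*\mu_{\Lambda^d}$ satisfies
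\[
\|\mu\|_\infty\ll|\Lambda_\cap[P]|^d\prod_l|\Lambda^l[P]|^{-1}\ll Z^d/|\Lambda[P]|.
\]
For any $\bm\mu$ as in Lemma~\ref{bias}, that lemma gives
\[
b(\mu_\Lambda,\bm\mu)\gg Z^{-d}b(\mu,\bm\mu)\gg Z^{-d}\prod_lb(\mu_{\Lambda^l},\bm\mu).
\]
Applying this to each of the $d$ arguments in turn, we obtain
\[
b(\Lambda)\gg Z^{1-C_d}\prod_{0\le l_1,\dots,l_d\le d}b(\mu_{\Lambda^{l_1}},\dots,\mu_{\Lambda^{l_d}}).
\]
In each factor some index $l$ is missing, and then all $d$ subgroups lie in $\Lambda_l$. By Lemma~\ref{bias}(i), that factor is $\gg b(\Lambda_l)$.
\end{proof}

The following two lemmas are versions of Weyl's inequality.

\begin{lem}\label{weyl}
Let $W$ be a function supported on $\OK^s[CP]$ which is an integral of characters against a measure of total variation at most $1$. Let $p$ be a polynomial over $\V$ of degree less than $d$. Then
\[
\sum_{\z\in\z_0+\Lambda}W(\z)e(\xi\cdot\mathbf F(\z)+p(\z))\ll|\Lambda[P]|\,b(\Lambda)^{2^{-d}}.
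\]
\end{lem}

\begin{proof}
Replace $\z$ by $\z'+\z_1+\dots+\z_d$, and average over $\z_1,\dots,\z_d\in\Lambda[P]$. By \eqref{coset}, only $O(|\Lambda[P]|)$ values of $\z'$ contribute. Fix one of them and expand $W$ into characters. The phase is then $d!\,\xi\cdot\Phi(\z_1,\dots,\z_d)$, plus terms each of which is independent of some $\z_i$. After $d$ applications of Cauchy's inequality these terms disappear, and the $2^d$-th power of the modulus of the average is at most $b(\Lambda)$.
\end{proof}

\begin{lem}\label{birch}
Let $0<\vartheta\le1$ be fixed. If $\xi\notin\fM(\Pi^\vartheta)$, then $b(\OK^s)\le\Pi^{-\vartheta s^*/(2dR)}$.
\end{lem}

\begin{proof}
This is the argument of Birch and Skinner. Put
\[
y_{i,l}=\Tr\big(d!\,\omega_l\,\xi\cdot\Phi(\z_1,\dots,\z_{d-1},\mathbf e_i)\big).
\]
Let $\mathcal N(\theta)$ count the $\z_1,\dots,\z_{d-1}\in\OK^s[P^\theta]$ for which every $y_{i,l}$ is within $P^{-d+(d-1)\theta}$ of an integer. Averaging over $\z_d$, and then applying \cite[Lemmas 2.2--2.4]{Bir} in $ns$ real variables as in \cite[\S3]{B17}, we have for $0<\theta\le1$
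\begin{align*}
b(\OK^s)&\ll\Pi^{-ds}\sum_{|\z_1|,\dots,|\z_{d-1}|\le2P}\prod_{i,l}\min\{P,\|y_{i,l}\|^{-1}\}\\
&\ll\Pi^{-(d-1)s+\eps}\mathcal N(1)\ll\Pi^{-(d-1)s\theta+\eps}\mathcal N(\theta).
\end{align*}
Take $\theta=\vartheta/(dR)$. If every tuple counted by $\mathcal N(\theta)$ lies on $\mathcal Z$, then $b(\OK^s)\ll\Pi^{-\theta s^*+\eps}$, as required. Otherwise some $R\times R$ minor is non-zero. Cramer's rule then gives a non-zero $a\in\OK$ with $|a|\ll P^{R(d-1)\theta}$, such that $a\xi$ differs from a point of $(\fd^{-1})^R$ by some $\beta'\ll P^{-d+R(d-1)\theta}$. Thus $\xi$ has a representation of height
\[
\ll\prod_v\max\{|a_v|,P^d|\beta'_v|\}^{n_v}\ll\Pi^{R(d-1)\theta}=o(\Pi^\vartheta),
\]
contrary to hypothesis.
\end{proof}

From now on we assume \eqref{new}, with $\nu$ small in terms of $d$, and $m$ large in terms of $d$ and $R$. We fix
\[
M=m+\lfloor m^{1-\nu}/(4d)\rfloor,\qquad B=(2d)^d,\qquad\vartheta=1/(20B),\qquad g=m^{d-21/20}.
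\]
Then $L\le M^{d-1}/(d-1)!\le(1+\frac12m^{-\nu})\binom{m+d-2}{d-1}$, so \eqref{Mcond} holds and Proposition~\ref{upper} is available. For an $i$-tuple $X$, put
\[
\Lambda_X=\{\z\in\OK^s:\Phi(X_G,\z)=\mathbf 0\text{ for all }G\subset[i]\text{ with }|G|=d-1\}.
\]

\begin{prop}\label{persist}
Let $\xi\notin\fM(\Pi^\vartheta)$, and let $\n_I\in\OK^R$ be given for each edge $I\subset[m-1]$. The number of $X\in\OK^{(m-1)s}[CP]$ with $\Phi_I(X)=\n_I$ for all these $I$, and with $b(\Lambda_X)>\Pi^{-g}$, is
\[
\ll\Pi^{(m-1)s-dR\binom{m-1}d-\cE}.
\]
\end{prop}

\begin{proof}
Let $\mathcal S_i$ be the set of $X\in\OK^{is}[CP]$ which satisfy the equations with $I\subset[i]$. For $\cY\subset\mathcal S_i$ and $X\in\mathcal S_i$, define the normalised quantities
\[
\langle\cY\rangle=|\cY|\,\Pi^{-is+dR\binom id},\qquad Z(X)=|\Lambda_X[P]|\,\Pi^{-s+dR\binom i{d-1}}.
\]
Proposition~\ref{upper} gives $\langle\mathcal S_i\rangle\ll\Pi^\cE$. By \eqref{pigeon}, any initial segment $X'$ of $X$ satisfies $1\ll Z(X')\ll Z(X)$.

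Put $k=\lfloor(M-m)/(d+2)\rfloor\ge m^{19/20}$ and $\zeta=m^{d-9/8}$. Call $X\in\mathcal S_{m-1}$ \emph{regular} if $Z(X)\le\Pi^\zeta$. Append to each irregular $X$ any $k$ vectors of $\Lambda_X[P]$, and count the resulting tuples by Proposition~\ref{upper}. This shows that the set of irregular $X$ has normalised size
\begin{equation}\label{irreg}
\ll\Pi^{\cE-k\zeta}.
\end{equation}

Define $i_0=0$ and
\[
i_{j+1}=\min\Big\{m-1,\ i_j+\Big\lfloor\frac{M-i_j}{d+2}\Big\rfloor\Big\},
\]
stopping at $i_J=m-1$. The numbers $M-i_j$ decrease geometrically until the last step, so $J=O_d(1+\nu\log m)$. Put $g_j=(2C_d)^{-j}\vartheta s^*/(2dR)$. If $\nu$ is small enough in terms of $d$, then $g_J\ge g$. By Lemma~\ref{birch}, $b(\OK^s)\le\Pi^{-g_0}$. Hence every $X$ which we must count has an initial segment in one of the sets
\[
\cY_j=\{X\in\mathcal S_{i_{j+1}}:b(\Lambda_{X_{[i_j]}})\le\Pi^{-g_j},\ b(\Lambda_X)>\Pi^{-g_{j+1}}\}\qquad(0\le j<J).
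\]

Fix $j$, and write $i=i_j$ and $i'=i_{j+1}$. Let $\cY^*$ be the set of $(X',Y_0,\dots,Y_d)$ with $X'\in\mathcal S_i$ and $(X',Y_l)\in\cY_j$ for every $l$. H\"older's inequality gives $|\cY^*|\ge|\cY_j|^{d+1}/|\mathcal S_i|^d$. For each element of $\cY^*$, apply Lemma~\ref{glue} with
\[
\Lambda=\Lambda_{X'},\qquad\Lambda_l=\Lambda_{(X',Y_l)},\qquad W=\Pi^{dR(\binom{i'}{d-1}-\binom i{d-1})}.
\]
Since $g_j=2C_dg_{j+1}$, the quantity $Z$ of that lemma is $\gg\Pi^{g_{j+1}}\ge\Pi^g$. As $Z(X')\gg1$, it follows that
\[
|\Lambda_\cap[P]|\gg\Pi^{g+s-dRe_1},\qquad e_1=\binom i{d-1}+(d+1)\Big(\binom{i'}{d-1}-\binom i{d-1}\Big).
\]
Append any $k$ vectors of $\Lambda_\cap[P]$. The resulting tuples consist of $i+(d+1)(i'-i)+k\le M$ vectors, and have prescribed values on
\[
\binom id+(d+1)\Big(\binom{i'}d-\binom id\Big)+ke_1
\]
distinct edges. Proposition~\ref{upper} therefore gives
\[
\langle\cY_j\rangle^{d+1}\langle\mathcal S_i\rangle^{-d}\,\Pi^{kg}\ll\Pi^\cE,\qquad\text{so that}\qquad\langle\cY_j\rangle\ll\Pi^{\cE-kg/(d+1)}.
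\]

By \eqref{coset}, an initial segment of length $l$ of a regular tuple has $O(\Pi^{s-dR\binom l{d-1}+\zeta})$ extensions in $\mathcal S_{l+1}$. The regular tuples with an initial segment in $\cY_j$ thus form a set of normalised size
\begin{equation}\label{reg}
\ll\Pi^{\cE+m\zeta-kg/(d+1)}.
\end{equation}
Finally, $\cE\le(2m)^{d-1/5}$, $k\zeta\ge m^{d-7/40}$, $m\zeta=m^{d-1/8}$ and $kg\ge m^{d-1/10}$. Hence \eqref{irreg} and \eqref{reg} are both $O(\Pi^{-\cE})$.
\end{proof}

\section{Application of the circle method}\label{s:circ}

Let $0<\Delta\le1$. Choose a smooth even function $w_0$, non-increasing on $[0,\infty)$, which equals $1$ on $[-1,1]$, vanishes outside $[-1-\Delta,1+\Delta]$, and has $w_0^{(k)}\ll_k\Delta^{-k}$. For $Y\in\V^{ms}$, let $w(Y)$ be the product of the values of $w_0$ at the $nms$ real coordinates of $Y$. Our estimates will be uniform in $\Delta$ subject to $\Delta\ge P^{-1/3}$. Since $w_0$ is an average of indicator functions of intervals, the Fourier transform of $X\mapsto w(X/P)$ on $\OK^{ms}$ has $L^1$-norm $O(\Pi^\eps)$.

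For $\alpha=(\alpha_\bj)\in\T^{Rr}$, put
\[
T_P(\alpha)=\sum_{X\in\OK^{ms}}w(X/P)e(\alpha\cdot\bm\Phi(X)).
\]
We do not estimate $|T_P|$ on the minor arcs. Instead, for a smooth function $\phi$ on $\T^{Rr}$, we consider
\[
\|\phi\|_*=\Pi^{-E}\sup_{\n\in\OK^{Rr}}\Big|\int_{\T^{Rr}}\phi(\alpha)T_P(\alpha)e(-\alpha\cdot\n)\D\alpha\Big|.
\]
Let $\|\phi\|_A$ be the sum of the moduli of the Fourier coefficients of $\phi$. This norm is submultiplicative, and does not increase under composition with an integral linear map. Moreover,
\begin{equation}\label{module}
\|\phi\phi'\|_*\le\|\phi\|_A\|\phi'\|_*.
\end{equation}

Throughout this section we assume that $\kappa\ge0$ is such that
\begin{equation}\label{hyp}
\#\{X\in\OK^{ms}[P]:\bm\Phi(X)=\n\}\ll\Pi^{E+\kappa}
\end{equation}
for all $\n$ and all $P\ge1$. This is trivial for $\kappa=Rrd$, and in \S\ref{s:local} we shall reduce $\kappa$ to zero. We put
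\[
H_0=\Pi^\vartheta,\qquad H_1=\Pi^{3\vartheta},\qquad H_2=\Pi^{1/4},
\]
and for $\bt\in\Z^m$ we write $\alpha(\bt)=\sum_\bj\alpha_\bj t_{j_1}\cdots t_{j_d}\in\T^R$.

\begin{lem}\label{test}
Let $\bt\in\Z^m$ be fixed, with some coordinate equal to $1$. If $\phi$ is a smooth function on $\T^R$ with $|\phi|\le1$ which vanishes on $\fM(H_0)$, then
\[
\|\phi(\alpha(\bt))\|_*\ll\Pi^{\kappa-\sqrt m}.
\]
\end{lem}

\begin{proof}
We may suppose that $t_m=1$. Substitute $\x_m=\z$ and $\x_j=\x_j'+t_j\z$ for $j<m$, and put $X'=(\x_1',\dots,\x_{m-1}')$. By multilinearity, $\bm\Phi(X)$ and $\bm\Phi(X',\z)$ are related by a unimodular integral matrix. We make the dual change of variables in $\alpha$, and the corresponding change in $\n$. The coefficient of $\mathbf F(\z)$ in the phase is then $\xi=\alpha(\bt)$.

Integrate over the coordinates indexed by multisets from $[m-1]$, and by edges containing $m$. The former prescribe every $\Phi_\bj(X')$, and the latter confine $\z$ to a coset of $\Lambda_{X'}$, or to the empty set. There remain
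\[
r'=\binom{m+d-2}{d-1}-\binom{m-1}{d-1}=O_d(m^{d-2})
\]
multisets. One of these corresponds to $\xi$, and the others contribute terms of degree less than $d$ in $\z$. By Lemma~\ref{weyl}, the integral defining $\|\phi(\alpha(\bt))\|_*$ is therefore
\[
\ll\Pi^\eps\sup_{\xi\notin\fM(H_0)}\sum_{X'}|\Lambda_{X'}[P]|\,b(\Lambda_{X'})^{2^{-d}},
\]
where $X'$ runs over the tuples of size $O(P)$ with the prescribed values of $\Phi_\bj(X')$.

The sum of $|\Lambda_{X'}[P]|$ counts $m$-tuples of size $O(P)$ at which all but $r'$ of the $\Phi_\bj$ are prescribed. By \eqref{hyp}, it is $O(\Pi^{E+\kappa+dRr'})$. So the terms with $b(\Lambda_{X'})\le\Pi^{-g}$ contribute $O(\Pi^{E+\kappa+dRr'-2^{-d}g+\eps})$. By Proposition~\ref{persist}, the other terms contribute
\[
\ll\Pi^{ms-dR\binom{m-1}d-\cE+\eps}=\Pi^{E+O_{d,R}(m^{d-1})-\cE+\eps}.
\]
Both bounds are acceptable, since $g=m^{d-21/20}$ and $\cE\ge m^{d-1/5}$.
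\end{proof}

To combine these estimates for different $\bt$, we need cut-off functions with small norm $\|\cdot\|_A$. We define them on $\T^N$ for any fixed $N$. A \emph{level} is a pair $\fh=(\fq,\bQ)$, where $\fq$ is a non-zero ideal and $\bQ=(Q_v)_{v\mid\infty}$ has entries in $\{1,2,4,\dots\}$. Put $|\fh|=\Nm\fq\prod_vQ_v^{n_v}$. There are $O(H^{1+\eps})$ levels with $|\fh|\le H$.

Fix a smooth function $\varpi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\varpi_1=\varpi$ and $\varpi_Q(x)=\varpi(x/Q)-\varpi(2x/Q)$ for $Q\ge2$. Then the functions $\varpi_\bQ(\beta)=\prod_v\varpi_{Q_v}(|\beta_v|)$ form a smooth partition of unity on $\V^N$. Define
\[
\psi_\fh(\alpha)=\sum_{\substack{\gamma\in\K^N\\\fq(\gamma)=\fq}}\varpi_\bQ(P^d(\alpha-\gamma)),\qquad\Psi_H=\sum_{|\fh|\le H}\psi_\fh.
\]
Each point at which $\psi_\fh\ne0$ has a representation of height $\asymp|\fh|$. For $H\le\Pi^{1/3}$, the uniqueness of such representations shows that $0\le\Psi_H\le1$, that $\Psi_H=1$ on $\fM(2^{-n}H)$, and that $\Psi_H=0$ outside $\fM(2^nH)$.

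\begin{lem}\label{wiener}
If $|\fh|\le\Pi^{1/3}$, then $\|\psi_\fh\|_A\ll\Pi^\eps$.
\end{lem}

\begin{proof}
By M\"obius inversion and the divisor bound, it suffices to consider the corresponding sum over all $\gamma\in((\fa\fd)^{-1})^N$, where $\fa\mid\fq$. Its Fourier coefficients vanish outside $\fa^N$. At $\n\in\fa^N$ the coefficient is $\Upsilon^Nf(P^{-d}\bQ\n)$, where $f$ is one of finitely many Schwartz functions and $\Upsilon=\Pi^{-d}\Nm\fa\prod_vQ_v^{n_v}\le1$. The lattice $P^{-d}\bQ\fa$ has covolume $\Upsilon$ and covering radius $O(1)$, so the sum of $|f|$ over its $N$-th power is $O(\Upsilon^{-N})$.
\end{proof}

For non-empty $U\subset[m]$, let $\alpha_U$ consist of those $\alpha_\bj$ for which $\bj$ is a multiset from $U$. Let $\mathcal T_U$ be the set of $\bt\in\Z^m$ supported on $U$, with $t_{\min U}=1$ and with the other coordinates in $U$ lying in $[2d]$. A non-zero form of degree $d$ in the variables indexed by $U$ vanishes on at most half of $\mathcal T_U$, by the Schwartz--Zippel lemma. Hence there is a positive integer $D\ll1$ with the following property:
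\begin{equation}\label{interp}
\begin{gathered}
\text{if $\mathcal T'\subset\mathcal T_U$ and $|\mathcal T'|>\tfrac12|\mathcal T_U|$, then $D\alpha_U$ is a fixed}\\
\text{integral linear function of the $\alpha(\bt)$ with $\bt\in\mathcal T'$.}
\end{gathered}
\end{equation}

\begin{lem}\label{prune}
If $H_1\le|\fh|\le H_2$, then $\|\psi_\fh(\alpha_U)\|_*\ll\Pi^{\kappa-\sqrt m+\eps}$.
\end{lem}

\begin{proof}
Suppose that $\psi_\fh(\alpha_U)\ne0$, and let $\alpha_U=\gamma+\beta$ be the corresponding representation. For $\bt\in\mathcal T_U$ we have $\alpha(\bt)=\gamma(\bt)+\beta(\bt)$. Hence $\sum_\fk\psi_\fk(\alpha(\bt))=1$, where $\fk=(\fa,\bQ')$ runs over the $O(\Pi^\eps)$ levels with $\fa\mid\fq$ and $Q_v'\le CQ_v$. It follows that $\psi_\fh(\alpha_U)$ is a sum of $O(\Pi^\eps)$ products
\begin{equation}\label{piece}
\psi_\fh(\alpha_U)\prod_{\bt\in\mathcal T_U}\psi_{\fk_\bt}(\alpha(\bt)).
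\end{equation}

Consider a point at which \eqref{piece} is non-zero. By \eqref{interp}, for each prime $\fp$ at least half of the $\bt$ satisfy
\[
\operatorname{ord}_\fp\fq(\gamma(\bt))\ge\operatorname{ord}_\fp\fq(\gamma)-\operatorname{ord}_\fp D.
\]
Likewise, for each infinite place $v$, at least half of them satisfy $|\beta(\bt)_v|\gg|\beta_v|$. Multiplying over all places, we obtain
\[
\prod_{\bt}h(\gamma(\bt),\beta(\bt))\gg h(\gamma,\beta)^{|\mathcal T_U|/2}.
\]
So some $\bt$ has $H_0^{3/2}\ll|\fk_\bt|\ll H_2$, and then $\psi_{\fk_\bt}$ vanishes on $\fM(H_0)$. Apply Lemma~\ref{test} to this factor of \eqref{piece}, and remove the others by \eqref{module} and Lemma~\ref{wiener}.
\end{proof}

\begin{lem}\label{minor}
We have $\|1-\Psi_{H_1}(\alpha)\|_*\ll\Pi^{\kappa-3}$.
\end{lem}

\begin{proof}
Put $G(U)=\|1-\Psi_{H_1}(\alpha_U)\|_*$. We attach to $U$ a product $\Theta$ of at most $B$ cut-off functions. If $|U|\le d$, let
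\[
\Theta=\prod_{\bt\in\mathcal T_U}\Psi_{H_1}(\alpha(\bt)).
\]
If $|U|>d$, split $U$ into $d+1$ parts of size at least $\lfloor|U|/(d+1)\rfloor$. Let $U_0,\dots,U_d$ be their complements in $U$, and let
\[
\Theta=\prod_{l=0}^d\Psi_{H_1}(\alpha_{U_l}).
\]
In either case, $\Theta\ne0$ implies that $\alpha_U\in\fM(CH_1^B)$. In the first case this follows from \eqref{interp}. In the second it holds because every coordinate of $\alpha_U$ occurs in some $\alpha_{U_l}$. Since $H_1^B=\Pi^{3/20}$, we have $\Psi_{H_2}(\alpha_U)=1$ wherever $\Theta\ne0$. Therefore
\[
1-\Psi_{H_1}(\alpha_U)=(1-\Psi_{H_2}(\alpha_U))(1-\Theta)+\sum_{H_1<|\fh|\le H_2}\psi_\fh(\alpha_U).
\]
If $\Theta_1,\Theta_2,\dots$ are the factors of $\Theta$, then $1-\Theta=\sum_i\Theta_1\cdots\Theta_{i-1}(1-\Theta_i)$. Lemma~\ref{wiener} gives $\|\Psi_H\|_A\ll H\Pi^\eps$. By \eqref{module} and Lemma~\ref{prune}, it follows that
\[
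G(U)\ll\Pi\Big(\max_i\|1-\Theta_i\|_*+\Pi^{\kappa-\sqrt m}\Big).
\]
For $|U|\le d$, the maximum is $O(\Pi^{\kappa-\sqrt m})$ by Lemma~\ref{test}. For $|U|>d$ it equals $\max_lG(U_l)$, where $|U_l|\le(1-\frac1{2d+2})|U|$. The recursion has depth $O_d(\log m)$, so
\[
G([m])\ll\Pi^{\kappa-\sqrt m+O_d(\log m)}\ll\Pi^{\kappa-3}.\qedhere
\]
\end{proof}

We turn to the major arcs. For $\gamma\in(\K/\fd^{-1})^{Rr}$ and $\beta\in\V^{Rr}$, put
\[
S(\gamma)=\EE_{X\bmod\fq(\gamma)}\,e(\gamma\cdot\bm\Phi(X)),\qquad\mathcal I(\beta)=\int_{\V^{ms}}w(Y)e(\beta\cdot\bm\Phi(Y))\D Y,
\]
and define
\[
A_\fq(\n)=\sum_{\fq(\gamma)=\fq}S(\gamma)e(-\gamma\cdot\n),\qquad J_\bQ(\y)=\int_{\V^{Rr}}\varpi_\bQ(\beta)\mathcal I(\beta)e(-\beta\cdot\y)\D\beta.
\]

\begin{lem}\label{major}
If $\fh=(\fq,\bQ)$ has $|\fh|\le H_2$, then
\[
\Pi^{-E}\int_{\T^{Rr}}\psi_\fh(\alpha)T_P(\alpha)e(-\alpha\cdot\n)\D\alpha=A_\fq(\n)J_\bQ(P^{-d}\n)+O(\Pi^{-4}).
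\]
\end{lem}

\begin{proof}
Let $\fq(\gamma)=\fq$ and $\varpi_\bQ(P^d\beta)\ne0$. Apply Poisson summation to $T_P(\gamma+\beta)$ in each residue class modulo $\fq$. The zero frequency gives $\Pi^{ms}S(\gamma)\mathcal I(P^d\beta)$, which produces the main term. A non-zero frequency $\Xi\in((\fq\fd)^{-1})^{ms}$ contributes at most
\[
\Pi^{ms}\Big|\int w(Y)e\big(P^d\beta\cdot\bm\Phi(Y)-P\,\Xi\cdot Y\big)\D Y\Big|.
\]
Taking the norm of a non-zero coordinate of $\Xi$, we see that
\[
\prod_v(P|\Xi_v|/Q_v)^{n_v}\gg\Pi/|\fh|\ge\Pi^{3/4}.
\]
Hence $\lambda=\max_vP|\Xi_v|/Q_v$ satisfies $\lambda\gg P^{3/4}$, and also $\lambda\gg|\Xi|/\Pi$. Integrate by parts in the variables at the place $v$ where the maximum is attained. Each step saves a factor
\[
\ll(Q_v+\Delta^{-1})/(P|\Xi_v|)\ll P^{1/3}/\lambda\ll\lambda^{-1/2}.
\]
The total contribution of the non-zero frequencies is therefore smaller than any fixed power of $P^{-1}$.
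\end{proof}

\section{The local factors}\label{s:local}

The functions $A_\fq$ and $J_\bQ$ do not depend on $P$, so we may estimate them at a scale of our choice. Given a level $\fh=(\fq,\bQ)$ with $|\fh|$ large, define $\Pi_\fh=P_\fh^n$ by $\Pi_\fh^{3\vartheta}=|\fh|$. Assume \eqref{hyp}, and suppose that $\Delta\ge P_\fh^{-1/3}$. Lemmas~\ref{prune} and~\ref{major}, applied with $P=P_\fh$ and $U=[m]$, give
\[
\sup_\n|A_\fq(\n)J_\bQ(P_\fh^{-d}\n)|\ll\Pi_\fh^{\kappa-3}.
\]
The function $A_\fq$ is periodic modulo $\fq$. As $\n$ runs over a residue class, the points $P_\fh^{-d}\bQ\n$ form a translate of a lattice of covering radius $\ll(|\fh|\Pi_\fh^{-d})^{1/n}=o(1)$. The function $\y\mapsto J_\bQ(\bQ^{-1}\y)$ has Fourier transform supported in a fixed ball, so its gradient is $O(\|J_\bQ\|_\infty)$ by Bernstein's inequality. We conclude that
\begin{equation}\label{local}
\|A_\fq\|_\infty\|J_\bQ\|_\infty\ll\Pi_\fh^{\kappa-3}.
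\end{equation}

Take $\Delta=1$, so that \eqref{local} holds for every level, being trivial when $|\fh|$ is bounded. The series $\sum_\fh\Pi_\fh^{-1}$ converges. By Lemmas~\ref{minor} and~\ref{major}, the left-hand side of \eqref{hyp} is therefore
\[
\le\Pi^E\|1\|_*\ll\Pi^E\Big(1+\Pi^{\kappa-3}+\sum_{\Pi_\fh\le\Pi}\Pi_\fh^{\kappa-3}\Big)\ll\Pi^{E+\max\{0,\kappa-2\}}.
\]
Starting from $\kappa=Rrd$ and repeating this argument finitely often, we find that \eqref{hyp} holds with $\kappa=0$.

Now $A_\OK=1$, and $J_{(1,\dots,1)}$ is not identically zero because $\mathcal I(0)>0$. So \eqref{local} shows that the series
\[
\mathfrak S=\sum_\fq A_\fq(\mathbf 0),\qquad\mathfrak J_w(\y)=\sum_\bQ J_\bQ(\y)
\]
converge absolutely, the second uniformly in $\y$, for each fixed $\Delta$. If $\Delta\ge P^{-1/3}$, then \eqref{local} applies uniformly to every level with $|\fh|>H_1$, since these have $P_\fh>P$. Their total contribution to $\mathfrak S\,\mathfrak J_w(\mathbf 0)$ is $O(\Pi^{-2})$. Lemmas~\ref{minor} and~\ref{major} thus give
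\begin{equation}\label{smooth}
N_w(P):=\sum_{\bm\Phi(X)=\mathbf 0}w(X/P)=\mathfrak S\,\mathfrak J_w(\mathbf 0)\,\Pi^E+O(\Pi^{E-2}),
\end{equation}
uniformly for $\Delta\ge P^{-1/3}$.

By the Chinese Remainder Theorem, $A_\fq(\mathbf 0)$ is multiplicative. Hence $\mathfrak S=\prod_\fp\chi_\fp$, where the product converges absolutely and, by orthogonality,
\[
\chi_\fp=\lim_{k\to\infty}(\Nm\fp)^{k(Rr-ms)}\,\#\{X\bmod\fp^k:\bm\Phi(X)\equiv\mathbf 0\bmod\fp^k\}.
\]
By Fourier inversion, the continuous function $\mathfrak J_w$ is the density of the image of $w(Y)\D Y$ under $\bm\Phi$. Put
\[
V(\eta)=(2\eta)^{-nRr}\vol\{Y\in\mathcal B^{ms}:|\bm\Phi(Y)|\le\eta\}.
\]
The weight $w$ lies between the indicator functions of $\mathcal B^{ms}$ and $(1+\Delta)\mathcal B^{ms}$. Since $\bm\Phi$ is homogeneous, it follows that
\[
\limsup_{\eta\to0}V(\eta)\le\mathfrak J_w(\mathbf 0)\le(1+\Delta)^{nE}\liminf_{\eta\to0}V(\eta).
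\]
Hence $\chi_\infty=\lim_{\eta\to0}V(\eta)$ exists and is finite, and $\mathfrak J_w(\mathbf 0)=\chi_\infty+O(\Delta)$. Finally,
\[
N_w(P/(1+\Delta))\le N_m(P)\le N_w(P).
\]
Taking $\Delta=(P/2)^{-1/3}$ in \eqref{smooth}, we obtain \eqref{asymp} with
\[
c=\chi_\infty\prod_\fp\chi_\fp.
\]

Suppose that \eqref{sys} has a non-singular solution over every completion of $\K$. By homogeneity, we may take these solutions to be integral at the finite places, and to give an interior point of $\mathcal B^{ms}$ at the infinite places. Hensel's lemma gives $\chi_\fp>0$ for every $\fp$, and the implicit function theorem gives $\chi_\infty>0$. Since the product converges absolutely, $c>0$. This completes the proof of Theorem~\ref{main}, and with it that of Theorem~\ref{sharp}.

\end{document}
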